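\documentclass[10pt,letterpaper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{thm3}{Theorem 3}
\numberwithin{equation}{section}

\begin{document}
\title{Hecke intersections and the heights of isogenous points on a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose a non-special curve in $Y(1)^2$ meets the modular curve of level $N$ in a non-CM point of degree $d$. We bound the height of the point by a power of $d\log N$, unless a Galois automorphism exchanges its coordinates up to isogeny. The Zilber-Pink conjecture follows for all curves in $Y(1)^n$ over $\Qb$ without a corresponding symmetry.
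\end{abstract}

\section{Introduction}

This paper concerns the intersections of a horizontal divisor on a modular curve with its Hecke translates. For CM divisors these intersection numbers are known exactly. For other divisors no formula is available, but the numbers satisfy a linear relation, and their positivity turns that relation into a bound for heights. We first recall the CM case, and then state the bound and its application to unlikely intersections.

\subsection{CM points}
The factorization of differences of singular moduli by Gross and Zagier \cite{GZ1} is the calculation of an intersection number of two CM divisors. Howard and Yang \cite{HY} refined it and inserted a Hecke correspondence, and Phillips \cite{Phillips} carried their result over to Shimura curves. On $X_0(N)$, numbers of this kind are local terms of the N\'eron-Tate pairing $\langle D,T_nD\rangle$, which for a Heegner divisor $D$ is governed by central derivatives of $L$-functions \cite{GZ2}. We will study the same pairing when $D$ is the Galois orbit of a point without complex multiplication. The central value then takes the place of the derivative.

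\subsection{Plane curves}
Identify $Y(1)$ with the $j$-line and let $\Phi_N$ be the $N$-th modular polynomial. Let $C\subset Y(1)^2$ be an irreducible curve over $\Qb$ which is not special. That is, $C$ is not given by $\Phi_n=0$ or by setting a coordinate equal to a singular modulus. Habegger \cite{Hab} conjectured that the points of $C$ with $\Phi_N=0$ have Weil height $O_C(\log 2N)$. B\'ezout's theorem only gives a bound polynomial in $N$. The basic known case is the following (\cite[Theorem 1.1]{Hab}, \cite[(17)]{HP1}).

\begin{thm1}[Habegger, Habegger-Pila]
If the two coordinates have different degrees on $C$, then the points of $C$ with $\Phi_N=0$ have height $O_C(\log 2N)$.
\end{thm1}

When the degrees are equal, the height bounds of Daw-Orr \cite{DO} and Papas \cite{Papas1,Papas2} require a second modular relation. They also require either a condition at the boundary or a coordinate common to the two relations. Our bound uses one relation and has no condition at the boundary.

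For $a,b\geqslant1$ let $C_{a,b}$ be the set of $(j_1',j_2')$ such that
$$\Phi_a(j_1',j_2)=\Phi_b(j_2',j_1)=0\quad\text{for some }(j_1,j_2)\in C.$$
This is a Hecke translate of the transpose of $C$. We call $C$ \textit{reversible} if some Galois conjugate of $C$ is contained in some $C_{a,b}$. The main result, proved in Section 6, is the following.

\begin{thm2}
There is an absolute constant $A$, and for each non-special irreducible curve $C\subset Y(1)^2$ over $\Qb$ a constant $c$, with the following property. Let $(j_1,j_2)\in C(\Qb)$ be a non-CM point with $\Phi_N(j_1,j_2)=0$. Put $d=[\QQ(j_1,j_2):\QQ]$ and $\Theta=c\,(d\log 2N)^A$. Then at least one of the following holds.\\
{\upshape (a)} We have $h(j_1)\leqslant\Theta$ and $h(j_2)\leqslant\Theta$.\\
{\upshape (b)} There are $\sigma\in\Gal(\Qb/\QQ)$ and $a,b\leqslant\Theta$ with $\Phi_a(\sigma j_1,j_2)=\Phi_b(\sigma j_2,j_1)=0$.\\
If $C$ is not reversible, then {\upshape (a)} always holds and $N\leqslant c\,d^{A}$.
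\end{thm2}

Reversibility is a strong condition. Two functions related by $\Phi_a$ have the same degree, so the curves of Theorem 1 are not reversible. Moreover, on a reversible curve every value of $j_2$ at a pole of $j_1$ is isogenous to a conjugate of a value of $j_1$ at a pole of $j_2$, where $\infty$ is isogenous only to itself. Since isogenies preserve integrality, no irreducible curve
$$(j_1^m-2)(2j_2^m-1)=f(j_1,j_2),$$
with $f$ of degree less than $m$ in each variable, is reversible.

\subsection{Unlikely intersections}
Now let $C\subset Y(1)^n$ be an irreducible curve over $\Qb$ contained in no proper special subvariety. The Zilber-Pink conjecture predicts that only finitely many points of $C$ lie on special subvarieties of codimension at least $2$. Habegger and Pila \cite[Theorem 2]{HP1} proved this for the points with a CM coordinate. Papas \cite{Papas2} recently treated two modular relations with a common coordinate. Two disjoint relations are treated in \cite{HP1} under a condition on degrees, and in \cite{DO,Papas1} under conditions at the boundary. The general case of disjoint relations is listed as open in \cite[\S1.1]{ADEF}.

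Call a pair of coordinates \textit{reversible} if the closure of the corresponding projection of $C$ is a reversible curve.

\begin{thm3}
Let $\{i,j\}$ and $\{k,l\}$ be distinct pairs of coordinates, and suppose $\{i,j\}$ is not reversible. Then $C$ has only finitely many points at which coordinates $i,j$ are isogenous and coordinates $k,l$ are isogenous. In particular, the Zilber-Pink conjecture holds for $C$ if at most one pair is reversible. Together with \cite{Papas2}, it holds whenever $C$ does not have two disjoint reversible pairs.
\end{thm3}

These results fall short of the two conjectures. We do not treat reversible curves, and the bound in Theorem 2 depends on $d$. We also note that \cite{ADEF} cites a December 2026 preprint of OpenAI entitled \textit{Effective Zilber-Pink for mixed Shimura varieties}, which we have not seen. A proof of the full conjecture would contain Theorem 3. Theorem 2 concerns intersections of the expected dimension, on which that conjecture makes no assertion.

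\subsection{Central values}
Here is the idea of the proof. The Galois orbit of our point gives a rational class $D$ in a modular Jacobian, and $D$ is supported on newforms with $L(f,1)=0$. We write this vanishing as a very unbalanced approximate functional equation (Proposition \ref{winding}) and pair it with $D$. The long sum consists essentially of negatives of intersection numbers, so it is bounded above (Proposition \ref{pairing}). The short sum contains the height of the point, minus a few intersection numbers. We use the curve $C$ to show that those are small (Proposition \ref{separation}). The argument fails when $D$ is invariant under the Fricke involution, and this is the source of alternative (b).

The use of the rank zero quotient goes back to Mazur \cite{Mazur} and Merel \cite{Merel}, and the use of positivity to Mumford \cite{Mumford}. The closest earlier method we know is that of Parent \cite{Parent}. Under a hypothesis on the size of that quotient, he bounds by a polynomial in $p$ the heights of quadratic points of $X_0(p)$ not coming from $X_0^+(p)(\QQ)$. Unbalanced functional equations are a standard analytic device, and Section 5 uses an auxiliary function of the usual Thue-Siegel kind.

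\subsection{Notation}
We write $h$ for the absolute logarithmic Weil height. For data defined over a number field $k$, the symbol $\sum_v$ denotes the sum over all embeddings of $k$ into $\CC$ and the fields $\CC_p$, divided by $[k:\QQ]$. Thus $h(a)=\sum_v\log^+|a|_v$. Analytic curves over $\CC_p$ are Berkovich curves. We put $U=\PP^1\smallsetminus\{0,1,\infty\}$ and let $E_s$ be the Legendre curve $y^2=x(x-1)(x-s)$. Implied constants are absolute, except in the appendix.

\section{Controlled varieties}

Fix a real number $K$ exceeding a large absolute constant. A real quantity is \textit{controlled} if it is at most $K^{O(1)}$. An algebraic number used as a coefficient or coordinate is controlled if its height is. A polynomial in a bounded number of variables is controlled if its degree and coefficients are, and a rational function is controlled if it is a quotient of two such polynomials. A closed set is controlled if it is cut out by a controlled number of controlled polynomials. No bound on fields of definition is included. In each statement below, the exponents in the conclusion depend only on those in the hypotheses.

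We use the following standard facts.
\begin{enumerate}
\item[(C1)] A controlled closed set has controlled degree, and its components have controlled Chow forms. Components, singular loci, intersections, and closures of images and preimages under controlled rational maps are controlled. In particular, isolated points are controlled. This is elimination theory and the arithmetic B\'ezout theorem \cite{BGS,KPS}.
\item[(C2)] If $n$ is controlled, so are $\Phi_n$ \cite{Cohen} and the $n$-th division polynomial of $E_s$.
\item[(C3)] A homogeneous linear system of controlled size with controlled coefficients has a controlled basis of solutions, by Cramer's rule.
\item[(C4)] Let $\theta$ satisfy a controlled equation over $\Qb(s)$. Its Puiseux coefficients, at a controlled point or at $\infty$ and up to a controlled order, are controlled \cite{Schmidt1}. If $H$ is the polar divisor of $s$ in $\Qb(s,\theta)$ and $k$ is controlled, then $H^0(kH)$ has a controlled basis (compare \cite{Schmidt2}).
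\end{enumerate}
For the last assertion one takes $\theta$ integral over $\Qb[s]$, writes a section as $\sum a_i(s)\theta^i$ divided by the discriminant, and applies (C3) to the conditions on its Puiseux expansions.

We also need three facts about elliptic curves.
\begin{enumerate}
\item[(E1)] If $\Phi_n(a,b)=0$ then $h(b)\ll h(a)+\log2n$. This follows from the variation of the Faltings height under isogeny.
\item[(E2)] If moreover $a$ is not CM, then $n\ll([\QQ(a,b):\QQ](1+h(a)))^{O(1)}$ \cite{MW1}.
\item[(E3)] Take a bounded number of non-CM elliptic curves over a number field $k$, pairwise non-isogenous over $\Qb$. Suppose the prime $\ell$ does not divide the discriminant of $k$ and exceeds a fixed polynomial in $[k:\QQ]$ and the heights of the curves. Then the image of Galois on their $\ell$-torsion contains the product of the groups $\SL_2(\FF_\ell)$ \cite[Theorem and Proposition 1]{MW2}.
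\end{enumerate}

An \textit{arc} on an irreducible variety is a point over $\Qb((t))$ of a dense open subset, which we are free to shrink. The next lemma is a quantitative form of the familiar fact that an amoeba is asymptotic to its tropical variety. We use the sup norm on $\RR^m$.

\begin{lemma}\label{arcs}
Let $V$ be a controlled irreducible variety and let $f_1,\dots,f_m$ be a bounded number of controlled rational functions, defined and nonzero at $z\in V(\Qb)$. Put $w_v=(-\log|f_i(z)|_v)_i$, and let $L$ be a controlled positive integer. There are $c_v\geqslant0$, with $\sum_vc_v$ controlled, such that for every $v$ some arc and some $r\geqslant0$ satisfy
$$|w_v-r\,(\ord f_i)_i|\leqslant 3|w_v|/L+c_v.$$
\end{lemma}

\begin{proof}
Write $w=w_v$. After permuting the $f_i$ and possibly inverting $f_1$, we have $w_1=|w|$. Choose integers $|a_i|\leqslant L$ with $|Lw_i-a_iw_1|\leqslant w_1$. Let $y$ be the map to affine space with the $2m$ coordinates $f_1^2(f_i^Lf_1^{-a_i})^{\pm1}$. Each coordinate of $y(z)$ has absolute value at most $e^{-|w|}$. As $v$ varies, only a controlled number of maps $y$ occur.

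If the origin lies in the closure of $y(V)$, there is an arc along which all coordinates of $y$ have positive order. Its vector $w'=(\ord f_i)_i$ satisfies $|Lw_i'-a_iw_1'|<2w_1'$, and we take $r=w_1/w_1'$. Otherwise (C1) gives a controlled polynomial with constant term $1$ vanishing on $y(V)$. Evaluating it at $y(z)$ bounds $|w|$ by the logarithm of its largest coefficient at $v$, plus the logarithm of its number of terms if $v\mid\infty$. In this case take $r=0$. Define $c_v$ to be the sum of these bounds over all such $y$.
\end{proof}

\begin{lemma}\label{monodromy}
Let $V\subset U^r$, $r\leqslant4$, be a controlled irreducible curve with nonconstant coordinates $s_i$. Isogenies below are taken at the geometric generic point.\\
{\upshape (a)} Isogenous curves $E_{s_i}$ are related by cyclic isogenies of controlled degree.\\
{\upshape (b)} If $\ell>\max(3,\deg s_i)$, the geometric monodromy group of $E_{s_i}[\ell]$ is $\SL_2(\FF_\ell)$.\\
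{\upshape (c)} Suppose $V$ is defined over a field of controlled degree, and choose one $E_{s_i}$ in each isogeny class. For all but a controlled number of primes $\ell$, their joint geometric monodromy group modulo $\ell$ is the product of the groups $\SL_2(\FF_\ell)$.
\end{lemma}

\begin{proof}
(a) A relation $\Phi_n=0$ forces $n\leqslant\deg j(E_{s_i})$.

(b) The group has index at most $\deg s_i$ in $\SL_2(\FF_\ell)$. The latter is generated by elements of order $\ell$, so it has no proper subgroup of index less than $\ell$.

(c) Consider the smooth points of $V$ at which $s_1$ is an integer between $2$ and $e^K$. There are at least $e^K-K^{O(1)}$ of them, all of controlled degree and height. By Siegel's class number bound, only a controlled number have a CM coordinate. By (E2) and B\'ezout's theorem, two of the chosen curves become isogenous at only a controlled number of the others. Pick a point of neither kind. Together with the field of definition of $V$, it generates a field of controlled degree and controlled logarithmic discriminant. By (E3), for all but a controlled number of $\ell$ the arithmetic monodromy group contains the product of the $\SL_2(\FF_\ell)$. The geometric monodromy group is therefore normal in this product. It surjects on each factor by (b), so taking commutators shows that it contains each factor.
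\end{proof}

\section{Hecke correspondences}

Put $M=4N$ and $\Gamma=\Gamma_0(M)$. Let $X=X_0(M)$ over $\QQ$, let $X^\circ$ be the complement of the cusps, and let $J$ be the Jacobian. The matrix $W=\left[\begin{smallmatrix}0&-1\\M&0\end{smallmatrix}\right]$ induces the Fricke involution. With $\lambda$ the Legendre modular function, set
$$s_1(\tau)=\lambda(2\tau),\qquad s_2=s_1\circ W.$$
Then $s_1$ is the projection $X\to X_0(4)=\PP^1$. It is \'etale over $U$, of degree $\psi\geqslant N$. The curves $E_{s_1}$ and $E_{s_2}$ have invariants $j(2\tau)$ and $j(2N\tau)$. Hence, \'etale locally on $X^\circ$, there is a cyclic isogeny $\varphi:E_{s_1}\to E_{s_2}$ of degree $N$, well defined up to sign. The number of cusps is at most $\sum_{a\mid M}\gcd(a,M/a)\ll M^{2/3}$.

By the Manin-Drinfeld theorem, all cusps have the same class in $\mathrm{Pic}(X)\otimes\QQ$. We use this class to map divisors to $J(\Qb)\otimes\RR$, compatibly with modular correspondences. We write $\langle\cdot,\cdot\rangle$ for the N\'eron-Tate pairing, and $h(P)=h(s_1(P))$.

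Let $R\subset\mathrm{M}_2(\ZZ)$ be the order of matrices with lower left entry divisible by $M$, and let $R_n$ be its set of elements of determinant $n$. Define
$$B_n(\tau)=\sum_{\gamma\in\Gamma\backslash R_n}(\gamma\tau),\qquad b_n=\#(\Gamma\backslash R_n).$$
This is a sum of Hecke correspondences defined over $\QQ$. It commutes with $W$, and it equals $T_n$ when $n$ is prime to $M$. If $Q$ occurs in $B_nP$, then $E_{s_i(Q)}$ and $E_{s_i(P)}$ are related by a cyclic isogeny of degree dividing $n$, for $i=1,2$.

\begin{lemma}\label{degrees}
{\upshape (a)} For $T\geqslant1$ we have $\sum_{n\leqslant T}b_n\ll T^2(\log2T)(\log M)^2$.\\
{\upshape (b)} For $D\in J(\Qb)\otimes\RR$ we have $|\langle D,B_nD\rangle|\leqslant b_n\langle D,D\rangle$.
\end{lemma}

\begin{proof}
(a) The series $\sum b_nn^{-s}$ is an Euler product which agrees with $\zeta(s)\zeta(s-1)$ away from $M$. For $p\mid M$, its Euler factor at $s=2$ is the ratio of additive volumes $\vol(R\otimes\ZZ_p)/\vol((R\otimes\ZZ_p)^\times)=(1-1/p)^{-2}$. Now take $s=2+1/\log 2T$.

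(b) The set $R_n$ is stable under the adjugate, so $B_n$ is self-adjoint. Its eigenvalues occur on $S_2(\Gamma)$, where its Petersson operator norm is at most $b_n$.
\end{proof}

\begin{proposition}\label{winding}
Let $T,T'>0$ satisfy $4\pi^2TT'=M$. On $J(\QQ)\otimes\RR$ we have
$$\sum_{n\geqslant1}\frac{e^{-n/T}}{n}B_n=\sum_{n\geqslant1}\frac{e^{-n/T'}}{n}WB_n.$$
\end{proposition}

\begin{proof}
Let $f$ be a newform of level dividing $M$, and consider $Z(s)=\sum B_nn^{-s}$ on the $f$-isotypic part of $S_2(\Gamma)$. The matrix coefficients of $Z(s)$ are the finite Godement-Jacquet integrals of the characteristic function of $\widehat R$. By \cite[Theorem 3.3]{GJ}, $Z(s)$ is $L(f,s)$ times a Dirichlet polynomial. The dual lattice of $R$ is $W^{-1}R$, so the Fourier transform of that characteristic function is $M^{-1}$ times the characteristic function of $W^{-1}\widehat R$. The local functional equations in the same theorem, with the functional equation of $L(f,s)$, therefore give
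$$Z^*(s)=-M^{1-s}\,WZ^*(2-s),\qquad Z^*(s)=(2\pi)^{-s}\Gamma(s)Z(s).$$
The left side of the proposition is $\frac1{2\pi i}\int_{(2)}\Gamma(s)T^sZ(1+s)\,ds$. Moving the contour past $s=0$ and applying the functional equation shows that the two sides differ by $Z(1)$.

The difference, an element of $\mathrm{End}(J)\otimes\RR$, thus vanishes on the $f$-isotypic differentials whenever $L(f,1)=0$. By Kolyvagin-Logachev \cite{KL}, or Kato \cite[Corollary 14.3]{Kato}, the factor $A_f$ of $J$ has finitely many rational points unless $L(f^\sigma,1)=0$ for every conjugate $f^\sigma$. On the factors of positive rank the difference kills all differentials, so it is zero.
\end{proof}

\section{Local intersection numbers}

In this section we estimate $\langle P,Q\rangle$ uniformly in $M$. Put $m_v=\log M$ if $v\mid\infty$ and $m_v=-\log|M|_v$ otherwise, so that $\sum_vm_v=2\log M$.

\subsection{Discs and Green functions}
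For $a,b\in U$ over a valued field, put $\rho(a)=\min(|a|,|1-a|)$ and
\begin{equation}\label{Lambda}
\Lambda(a,b)=\log^+\frac{\rho(a)}{|a-b|}=\max\Big(0,\min\Big(-\log\Big|\frac ba-1\Big|,\,-\log\Big|\frac{1-b}{1-a}-1\Big|\Big)\Big).
\end{equation}
A unit $f$ on the non-archimedean open unit disc satisfies $|f(z)/f(0)-1|\leqslant|z|$. So any analytic map $f$ from that disc to $U$ satisfies
\begin{equation}\label{Schwarz}
\Lambda(f(0),f(z))\geqslant-\log|z|.
\end{equation}

\begin{lemma}\label{split}
There is an absolute constant $c_0$ with the following property. Let $n$ be even, and let $a$ be a point of $U$ over $\CC_p$ or over the completed field of Puiseux series. Then $E_s[n]$ is constant on the disc $|s-a|<|n|^{c_0}\rho(a)$.
\end{lemma}

\begin{proof}
If $|j(E_a)|>1$, the family is a quadratic twist of a Tate curve on the disc of radius $\rho(a)$. The Tate parameter and the twisting parameter are units there, so they have $n$-th roots on the smaller disc.

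If $|j(E_a)|\leqslant1$, then $|a|$ and $|1-a|$ are bounded above and below, and they equal $1$ unless $p=2$. A bounded change of variables gives a smooth model on the smaller disc. If $|n|=1$ its $n$-torsion is \'etale, hence constant. Otherwise, extend a point of $E_a[n]$ to a section $\xi$ by smoothness. The section $n\xi$ lies in the formal group and has size $O(|n|^{c_0})$. For $c_0$ large we can divide it by $n$ using the formal logarithm, and subtracting the result from $\xi$ gives a torsion section.
\end{proof}

Put $r_v=|2M|_v^{c_0}$ for finite $v$ and $r_v=1/2$ for $v\mid\infty$. For $P\in X^\circ(\Qb)$, the disc of radius $r_v\rho(s_1(P))$ about $s_1(P)$ lifts to a disc $\Omega_v(P)\subset X^\circ$ containing $P$. It has the coordinate $z_v=(s_1-s_1(P))/r$, where $|r|_v$ is this radius. For $Q\neq P$ define
$$\delta_v(P,Q)=\begin{cases}-\log|z_v(Q)|_v&\text{if }Q\in\Omega_v(P),\\0&\text{otherwise,}\end{cases}\qquad\delta(P,Q)=\sum_v\delta_v(P,Q).$$
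Away from $M\infty$ and the cusps, $\delta_v$ is the usual local intersection number.

We next fix probability measures $\nu_v$ on $X_0(4)=\PP^1$. For finite $v$, take the normalized pullback under $j(\tau)$ of the mass at the Gauss point. For $v\mid\infty$, take a fixed smooth measure supported outside the preimage of the region $\mathrm{Im}(\tau)\geqslant1$ of $X(1)$. Put $\mu_v=s_1^*\nu_v/\psi$. Let $g_v(x,y)$ be the symmetric Green function on $X$ with
$$-dd^cg_v(\cdot,y)=[y]-\mu_v,\qquad\int g_v(\cdot,y)\,d\mu_v=0,$$
where $dd^c\log|f|=[\mathrm{div}f]$; see \cite{Thuillier} for finite $v$. By uniqueness,
\begin{equation}\label{fibre}
\sum_{y\in s_1^*(a)}g_v(x,y)=\log\frac{\max(1,|s_1(x)|_v)\max(1,|a|_v)}{|s_1(x)-a|_v}+O(1),
\end{equation}
since the left side is the Green function of $\nu_v$. The error vanishes unless $v\mid2\infty$.

On divisors of degree zero, $-\sum_vg_v$ is the N\'eron-Tate pairing \cite{Gross}. Representing the cuspidal class by fibres of $s_1$ and using (\ref{fibre}), we obtain for $P\ne Q$
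\begin{equation}\label{Neron}
\langle P,Q\rangle=\frac{h(P)+h(Q)+O(1)}{\psi}-\sum_vg_v(P,Q).
\end{equation}
The same formula holds for $P=Q\in X^\circ$ if $g_v(P,P)$ denotes the limit of $g_v(P,y)+\log|s_1(y)-s_1(P)|_v$ as $y\to P$ (\cite[\S5]{Gross}).

\subsection{The case of $v\mid\infty$}

\begin{lemma}\label{arch}
For $v\mid\infty$ we have $g_v\geqslant-O(m_v/\psi)$.
\end{lemma}

\begin{proof}
By continuity we may assume $y$ is not a cusp. The function $u=-g_v(\cdot,y)$ is subharmonic off the support $S$ of $\mu_v$, so it attains its maximum at some $x_0\in S$. Put $w=u(x_0)-u\geqslant0$. The density of $\mu_v$ with respect to hyperbolic measure is $O(1/\psi)$, so $\Delta w\leqslant O(1/\psi)$ for the hyperbolic Laplacian. Hence $(e^{t\Delta}w)(x_0)\ll t/\psi$.

At time $1$ the heat kernel is bounded on $S\times S$, because it is dominated by that of $\Gamma_0(4)$. The volume of $X^\circ$ is $2\pi\psi$. By Selberg's bound $3/16$ for the spectral gap \cite{Selberg}, the heat kernel on $S\times S$ at time $t\geqslant1$ is $1/2\pi\psi+O(e^{-3t/16})$. For some $t\ll\log M$ this is at least $1/4\pi\psi$. Therefore
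$$u(x_0)=\int w\,d\mu_v\ll(e^{t\Delta}w)(x_0)\ll(\log M)/\psi.\qedhere$$
\end{proof}

\subsection{The case of $v\mid p$}

\begin{lemma}\label{finite}
For $v\mid p$ and $y\in X(\Qb)$ we have $g_v(\cdot,y)\geqslant-O(m_v/\psi)$.
\end{lemma}

\begin{proof}
Again $u=-g_v(\cdot,y)$ attains its maximum on the support of $\mu_v$. If $p\nmid M$ this is one point, where $u=0$.

Suppose $p^n\|M$ with $n\geqslant1$. Pull $u$ back to the connected modular curve $X(p^nM_0)$, where $M_0\geqslant3$ is prime to $p$ and divisible by $M/p^n$. Use the regular Katz-Mazur model over $\ZZ_p^{\mathrm{ur}}[\zeta_{p^n}]$, a ring of ramification index $e=p^{n-1}(p-1)$. By \cite[Theorem 13.7.6]{KM}, its special fibre is the reduced union of $m=p^{n-1}(p+1)$ curves $I_1,\dots,I_m$, each passing through every supersingular point. If $d_0$ is the degree of $j$ on $X(M_0)$, there are $(p-1)d_0/12$ supersingular points, and
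$$j^*(\infty)\cdot I_i=d_0\,|\SL_2(\ZZ/p^n)|/m=p^{2n-1}(p-1)d_0.$$

Write the value of $u$ at the Berkovich point attached to $I_i$ as $-a_i\log(p)/e$. The normalization of $g_v$ says that $\sum a_i=0$. Let $\mathcal Y$ be the closure of the pullback of $y$, averaged over its local conjugates. Since $j$ has degree $6\psi$ on $X$, the equation for $dd^cu$ says that
$$\mathcal Y-\frac{1}{6\psi}\,j^*(\infty)+\sum_ia_iI_i$$
is orthogonal to every component. Suppose $a_1$ is the smallest $a_i$, and intersect with $I_1$. As $\mathcal Y\cdot I_1\geqslant0$, we find
$$\frac{(p-1)d_0}{12}\sum_i(a_i-a_1)\leqslant\frac{p^{2n-1}(p-1)d_0}{6\psi}.$$
Hence $\max u=-a_1\log(p)/e\leqslant 2p\log(p)/((p^2-1)\psi)$.
\end{proof}

\subsection{Cases combined}
A \textit{cusp disc} is a connected component of the preimage in $X$ of the region $|j|_v>1$ if $v$ is finite, or of the region $\mathrm{Im}(\tau)>1$ of $X(1)$ if $v\mid\infty$. It is an open disc centered at a cusp. Its coordinate $t$, with $|t|<1$, is a constant multiple of a root of the Tate parameter $q$, of order at most $M$. Call $P$ \textit{deep} at $v$ if it lies in a cusp disc and, when $v\mid\infty$, lies over $\mathrm{Im}(\tau)>2$. Put $\varepsilon_v(P)=-\log|t(P)|_v$ if $P$ is deep, and $\varepsilon_v(P)=0$ otherwise.

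\begin{lemma}\label{upper}
For $P\in X^\circ(\Qb)$ and $y\neq P$ we have $g_v(P,y)\leqslant\delta_v(P,y)+\varepsilon_v(P)+O(m_v)$. Moreover, $\sum_v\varepsilon_v(P)\ll M^{-1/3}(h(P)+\log M)$.
\end{lemma}

\begin{proof}
Apply Lemmas \ref{arch} and \ref{finite} to all but one of the terms in (\ref{fibre}). This bounds $g_v(P,y)$ by $O(m_v)$ minus the logarithm of the chordal distance between $s_1(P)$ and $s_1(y)$. Also, $g_v(P,\cdot)$ is subharmonic away from $P$.

If $P$ is not deep, it follows that $g_v(P,\cdot)\leqslant O(m_v)$ on the boundary of $\Omega_v(P)$. Apply the maximum principle to $g_v(P,\cdot)$ outside this disc and to $g_v(P,\cdot)+\log|z_v|$ inside it.

If $P$ is deep, the same argument applies to its cusp disc. It gives $g_v(P,y)\leqslant O(m_v)$ outside that disc, and inside it
$$g_v(P,y)\leqslant-\log|t(y)/t(P)-1|+\varepsilon_v(P)+O(m_v).$$
The first term is at most $\delta_v(P,y)+O(m_v)$. For finite $v$ this is (\ref{Schwarz}), applied to $s_1$ on the disc $|t/t(P)-1|<1$. For $v\mid\infty$ it follows from $|ds_1/d\log q|\ll\rho(s_1)$.

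If $c$ is the center of a cusp disc, then $g_v(\cdot,c)+\log|t|$ is harmonic on that disc, so it is at least $-O(m_v/\psi)$. Hence $\varepsilon_v(P)\leqslant\sum_c\big(g_v(P,c)+O(m_v/\psi)\big)$, the sum being over all cusps. Since $\langle P,c\rangle=0$, formula (\ref{Neron}) gives $\sum_vg_v(P,c)=(h(P)+O(1))/\psi$. The second claim follows from the count of cusps.
\end{proof}

\begin{proposition}\label{pairing}
For distinct $P,Q\in X^\circ(\Qb)$ the following hold.\\
{\upshape (a)} $\langle P,Q\rangle\leqslant O\big((h(P)+h(Q)+\log M)/M\big)$.\\
{\upshape (b)} $\langle P,Q\rangle\geqslant-\delta(P,Q)-O(M^{-1/3}h(P)+\log M)$.\\
{\upshape (c)} $\langle P,P\rangle\geqslant h(P)-O(M^{-1/3}h(P)+\log M)$.
\end{proposition}

\begin{proof}
For (a), insert Lemmas \ref{arch} and \ref{finite} in (\ref{Neron}). For (b), insert Lemma \ref{upper}. Letting $y\to P$ in that lemma gives $g_v(P,P)\leqslant\log\rho(s_1(P))+\varepsilon_v(P)+O(m_v)$. Now $\rho(s)$ equals $|s||1-s|/\max(1,|s|)$, up to a bounded factor when $v\mid\infty$. So $\sum_v\log\rho(s_1(P))=-h(P)+O(1)$, which proves (c).
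\end{proof}

\section{Level structures}

In this section we bound $\delta(P,Q)$. When $P$ and $Q$ are close on $X$, their isogenies induce the same map on $\ell$-torsion. For large $\ell$ this happens on only a small proportion of the sheets of a certain cover, and we construct a function vanishing there to high order.

Call a curve in $U^2$ \textit{admissible} if it is irreducible and controlled, both coordinates are nonconstant, and the two Legendre curves are not isogenous at its geometric generic point.

\begin{proposition}\label{separation}
Suppose $\log M$ and $L\geqslant1$ are controlled. Let $P\ne Q$ be non-CM points of $X^\circ$ of controlled degree, whose images under $(s_1,s_2)$ lie on admissible curves $C$ and $C'$. Then one of the following holds.\\
{\upshape (i)} One of $h(P)$, $h(Q)$ is controlled.\\
{\upshape (ii)} There are isogenies $E_{s_1(P)}\to E_{s_2(Q)}$ and $E_{s_2(P)}\to E_{s_1(Q)}$ of controlled degree.\\
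{\upshape (iii)} We have $\delta(P,Q)\leqslant(h(P)+h(Q))/L+K^{O(1)}$.
\end{proposition}

We may assume $s_1(P)\neq s_1(Q)$, since otherwise $\delta(P,Q)=0$. Write $s_1,s_2,s_1',s_2'$ for the coordinates on $C\times C'$, and let $z$ be the image of $(P,Q)$. Let $V$ be either $C\times C'$ or a controlled irreducible curve in it, and suppose $z$ is a smooth point of $V$.

For a controlled prime $\ell\nmid M$, consider the finite \'etale cover of the normalization of $V$ classifying pairs of isomorphisms up to sign
$$\pm\alpha:E_{s_1}[\ell]\to E_{s_2}[\ell],\qquad\pm\alpha':E_{s_1'}[\ell]\to E_{s_2'}[\ell].$$
The isogenies $\varphi$ at $P$ and $Q$ define a point $z_\ell$ above $z$. Let $V_\ell$ be the component containing it. A \textit{frame} at a point of $V_\ell$ is a choice of the signs and of bases $\xi_1,\xi_2$ of $E_{s_1}[\ell]$ and $\xi_1',\xi_2'$ of $E_{s_1'}[\ell]$. Put $\xi_3=\xi_1+\xi_2$ and $\xi_3'=\xi_1'+\xi_2'$. For a frame over a valued field, let $\kappa$ be the least of the eight numbers
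$$\Lambda(s_i,s_i'),\qquad\Lambda(x(\xi_r),x(\xi_r')),\qquad\Lambda(x(\alpha\xi_r),x(\alpha'\xi_r'))\qquad(i\leqslant2,\ r\leqslant3).$$
The $x$-coordinates lie in $U$ because $\ell$ is odd.

By (C1) and (C2), the components of the variety of frames are controlled. The function field of $V_\ell$ is generated over that of $V$ by the coefficients of $\prod_{\xi\ne0}(X_0-x(\xi)-X_1x(\alpha\xi))$ and of its analogue for $\alpha'$. It therefore has a controlled primitive element, and (C4) applies to the covering curves used below.

\begin{lemma}\label{places}
One can choose a frame at $z_\ell$ for each $v$ so that the resulting numbers $\kappa_v$ satisfy
$$\delta(P,Q)\leqslant\sum_v\kappa_v+O\big(\log\ell+\log(h(P)+\log M)\big).$$
\end{lemma}

\begin{proof}
For finite $v$, shrink $\Omega_v(P)$ by the factor $|\ell|_v^{c_0}$. This changes $\delta$ by $O(\log\ell)$ and makes $E_{s_1}[\ell]$ constant on the disc. If $Q$ lies in the disc, transport a basis from $P$ to $Q$; otherwise choose any frame. The eight functions $s_i$, $x(\xi_r)$, $x(\varphi\xi_r)$ map the disc analytically to $U$. For finite $v$ we conclude by (\ref{Schwarz}).

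For $v\mid\infty$, the hyperbolic metric of $U$ is $\gg|ds|/(\rho(1+|\log\rho|))$. By the Schwarz-Pick lemma, (\ref{Schwarz}) holds for each of the eight functions $f$ with an error $O(1)+\log(1+|\log\rho(f(P))|)$. A torsion point of $E_s$ has $h(x(\xi))\ll1+h(s)$, so $h(f(P))\ll h(P)+\log M$ by (E1). Concavity of the logarithm now bounds the sum of the errors.
\end{proof}

We view arcs as points over the completed Puiseux field, with $|\cdot|=e^{-\ord}$. Over this field $\Lambda(s,s')>0$ is an equivalence relation, whose classes are the discs of Lemma \ref{split}. For equivalent $s,s'$, transport across the disc gives an isomorphism $\iota:E_s[\ell]\to E_{s'}[\ell]$. In the case of good reduction, $\iota$ is compatible with specialization. In the case of multiplicative reduction, it preserves the Weil pairing and is $\pm1$ on the subgroup $\mu_\ell$ of the Tate curve. Write $\iota_i$ for this map when $(s,s')=(s_i,s_i')$.

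\begin{lemma}\label{match}
If an arc of frames has $\kappa>0$, then
\begin{equation}\label{matching}
\alpha'=\pm\iota_2\alpha\iota_1^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
An equivalence class in the $x$-line is an open disc containing at most one branch point of $E_s\to\PP^1$. Its preimage is one open disc, or two discs exchanged by $-1$. An open disc in $E_s$ lies in a coset of the formal group, which is torsion free in residue characteristic $0$. So torsion points with equivalent $x$-coordinates agree up to sign.

By (\ref{Schwarz}), $x(\xi)$ is equivalent to $x(\iota\xi)$. Hence $\xi_r'=\pm\iota_1\xi_r$ and $\alpha'\xi_r'=\pm\iota_2\alpha\xi_r$ for $r=1,2,3$. In each of these two families the sign is independent of $r$, because $\xi_3=\xi_1+\xi_2$.
\end{proof}

Let $H$ and $H'$ be the polar divisors of $s_1$ and $s_1'$. Our aim is to find a controlled prime $\ell$, a controlled $k\geqslant1$, and a nonzero controlled function $F$ on $V_\ell$ such that every arc of frames satisfies
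\begin{equation}\label{aux}
\ord F+k\ord(H+H')\geqslant2kL\,\kappa.
\end{equation}
Below, $K_1,K_2,\dots$ are controlled quantities that do not depend on $\ell$.

\subsection{The case of a surface}

\begin{lemma}\label{surface}
If $V=C\times C'$, there are $\ell$, $k$, $F$ satisfying {\upshape (\ref{aux})}.
\end{lemma}

\begin{proof}
Let $\overline C$ and $\overline C{}'$ be the smooth projective models, and let $\wt C$ and $\wt C'$ be their covers classifying $\pm\alpha$ and $\pm\alpha'$ of determinant $N$. For large $\ell$ these are connected of degree $n=|\PSL_2(\FF_\ell)|$, by Lemma \ref{monodromy}(b). Then $V_\ell$ is open in $\wt C\times\wt C'$. By the Riemann-Hurwitz formula both genera are at most $K_1n$. Put $k=K_1+1$, so that
$$\mathcal H=H^0(\wt C,kH)\otimes H^0(\wt C',kH')$$
has dimension at least $n^2$. If $C=C'$, let $\Delta$ and $\wt\Delta$ be the diagonals of $\overline C$ and $\wt C$. Otherwise let them be empty.

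Let $\Sigma$ be the set of pairs $(c,c')\in\overline C\times\overline C{}'$ with the same image in $(\PP^1)^2$, omitting those $(c,c)\in\Delta$ for which $c$ lies over $U^2$ and $s_1$ is unramified at $c$. It has controlled cardinality. Consider an arc with $\kappa>0$. If it is not centered over $\Sigma$, then (\ref{matching}) shows that it is centered on $\wt\Delta$, at a point where $s_1-s_1'$ is a local equation. In this case $\kappa\leqslant\ord\wt\Delta$.

Suppose it is centered over $(c,c')\in\Sigma$. Let $t,t'$ be local parameters at $c,c'$, chosen equally when $(c,c')\in\Delta$, and put $o=\min(\ord t,\ord t')$. The two functions $s_i-s_i'$, with the coordinates inverted at poles, have order at least $\kappa$. They generate the product of the ideal of $\Delta$ and an ideal of finite colength, since $(s_1,s_2)$ is birational onto its image. By B\'ezout's theorem the colength is at most $K_2$. Thus $\kappa\leqslant\ord\Delta+K_2o$.

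If $\ord\Delta>o$, the two points of $\overline C$ given by the arc lie in the disc $|t'-t|<|t|$. By (\ref{Schwarz}), transport across this disc induces $\iota_1$ and $\iota_2$. So (\ref{matching}) says that the two points of $\wt C$ lie on the same lift of the disc, which gives $\ord\wt\Delta\geqslant\ord\Delta-o$. In either case,
\begin{equation}\label{kappa}
\kappa\leqslant\ord\wt\Delta+(K_2+1)\,o.
\end{equation}

Call a point of $\wt C\times\wt C'$ over $\Sigma$ \textit{bad} if it is the center of an arc with $\kappa>0$. A point with ramification indices $e,e'$ corresponds to $ee'$ pairs $(\pm\alpha,\pm\alpha')$ over the Puiseux fields in $t$ and $t'$. If the point is bad, each of these pairs satisfies (\ref{matching}) for a suitable embedding of the two fields into that of the arc. By the description of $\iota$ above, there are at most $\ell$ possibilities for each $\pm\iota_i$ once $(c,c')$ is fixed. Therefore $\sum ee'\leqslant n\ell^2$, the sum being over the bad points above $(c,c')$.

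Let $b$ be the least integer exceeding $2kL(K_2+2)$. We ask that $F\in\mathcal H$, viewed as a section, vanish to order $b$ along $\wt\Delta$ and lie in $(t,t')^b$ at each bad point. The first requirement imposes at most
$$\sum_{a<b}\dim H^0(\wt C,2kH+aK_{\wt C})\leqslant K_3n$$
linear conditions, where $K_{\wt C}$ is a canonical divisor. The second imposes at most $b^2ee'$ at each bad point, hence at most $K_4n\ell^2$ in all. Since $n\gg\ell^3$ and $\log M$ is controlled, there is a controlled prime $\ell\nmid M$ for which the total is less than $n^2$. The conditions are the vanishing of derivatives and Puiseux coefficients of controlled order. So (C3) and (C4) give a controlled solution $F\neq0$, and (\ref{aux}) follows from (\ref{kappa}).
\end{proof}

\subsection{The case of a curve}

\begin{lemma}\label{curve}
If $V$ is a curve, then {\upshape (i)} or {\upshape (ii)} of Proposition {\upshape\ref{separation}} holds, or there are $\ell$, $k$, $F$ satisfying {\upshape (\ref{aux})}.
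\end{lemma}

\begin{proof}
If a coordinate is constant on $V$, then (i) holds. If $V$ is not defined over $\QQ(z)$, then $z$ lies on two distinct conjugates of $V$, and (i) holds by (C1). Otherwise Lemma \ref{monodromy} applies. We take $\ell$ large and outside its exceptional set. Let $n$ be the degree of $V_\ell\to V$.

Since $s_1\ne s_1'$ on $V$, there are at most $K_1$ places of $\Qb(V)$ at which both $\Lambda(s_i,s_i')$ are positive. On an arc centered at such a place, with local parameter $t$, we have $\kappa\leqslant K_1\ord t$. We claim that at each of these places only $O(n/\ell)$ of the $n$ sheets satisfy (\ref{matching}).

Suppose one of the four Legendre curves is generically isogenous to none of the others. Its factor of the monodromy group moves one of $\pm\alpha,\pm\alpha'$ through $|\PSL_2(\FF_\ell)|$ values and fixes the other. The claim follows. If there is no such curve, admissibility leaves two cases. If $E_{s_1}\sim E_{s_2'}$ and $E_{s_2}\sim E_{s_1'}$, then (ii) holds by Lemma \ref{monodromy}(a).

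In the remaining case there are cyclic isogenies $\beta_i:E_{s_i}\to E_{s_i'}$ of degree at most $K_2$. The curves at $z$ have no CM, so $\varphi_Q\beta_1$ and $\beta_2\varphi_P$ are proportional. Hence $\alpha'=\pm a\beta_2\alpha\beta_1^{-1}$ for some $a\in\FF_\ell^\times$, first at $z_\ell$ and then on all of $V_\ell$. In particular $n=|\PSL_2(\FF_\ell)|$, and (\ref{matching}) becomes
$$\alpha(\beta_1^{-1}\iota_1)\alpha^{-1}=\pm a^{-1}\beta_2^{-1}\iota_2.$$
If $\beta_1^{-1}\iota_1$ is not scalar, this has $O(\ell)$ solutions of given determinant, which proves the claim.

It remains to exclude the scalar case. Suppose first that $E_{s_1}$ has good reduction. Then $\beta_1$ reduces to an endomorphism which is scalar modulo $\ell$. Its discriminant is divisible by $\ell^2$ and has absolute value at most $4K_2$, so it is zero. The endomorphism is thus an integer with cyclic kernel, hence $\pm1$. So $\beta_1$ is an isomorphism respecting the labelled $2$-torsion, and $s_1=s_1'$, a contradiction. Suppose next that the reduction is multiplicative. The Tate parameters are multiplicatively dependent and satisfy $|q'/q-1|<1$, so $q=q'$. The six Legendre parameters of this Tate curve are pairwise inequivalent, so again $s_1=s_1'$. This proves the claim.

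Let $\wt V$ be the smooth projective model of $V_\ell$. As before, $\dim H^0(\wt V,kH)\geqslant n$ for a controlled $k$ independent of $\ell$. Let $b$ be the least integer exceeding $2kLK_1$. We ask that the section $F$ be divisible by $t^b$ at each center of an arc with $\kappa>0$. By the claim this imposes $O(bK_1n/\ell)$ conditions. For a suitable controlled $\ell$ there is a nonzero solution, and it can be chosen controlled by (C3) and (C4).
\end{proof}

\subsection{Cases combined}

\begin{proof}[Proof of Proposition {\upshape\ref{separation}}]
Suppose we have $\ell$, $k$, $F$ satisfying (\ref{aux}) on $V$. We show that (iii) holds unless $z$ lies in a controlled proper closed subset of $V$.

By (\ref{Lambda}), $\kappa=\max(0,\min_i(-\log|f_i|))$ for sixteen controlled functions $f_i$ on the variety of frames. On each component, omit those which vanish identically; $s_1'/s_1-1$ is never omitted. If $z$ avoids a controlled proper closed subset, then $F$, $s_1$, $s_1'$ and the remaining $f_i$ are defined and nonzero at every frame above $z_\ell$. The expression
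$$G=-\log|F|+k\log^+|s_1|+k\log^+|s_1'|-2kL\kappa$$
is a positively homogeneous function of the logarithms of their absolute values. It has controlled Lipschitz constant, and it is nonnegative on arcs by (\ref{aux}).

Apply Lemma \ref{arcs} at each frame above $z_\ell$. There is a controlled number of frames, and each satisfies $\sum_v|w_v|\leqslant K^{O(1)}(1+h(P)+h(Q))$. Choosing the integer in that lemma large enough, we obtain
$$\sum_v\min_{\text{frames}}G_v\geqslant-\tfrac k2(h(P)+h(Q))-K^{O(1)}.$$
The value $F(z_\ell)$ does not depend on the frame. By the product formula, the frames of Lemma \ref{places} therefore satisfy
$$\sum_v\kappa_v\leqslant\frac{3}{4L}(h(P)+h(Q))+K^{O(1)}.$$
The error in Lemma \ref{places} is at most $h(P)/4L+K^{O(1)}$, so (iii) holds.

Now start with $V=C\times C'$ and Lemma \ref{surface}, adding the singular locus to the exceptional set. Either (iii) holds, or $z$ is controlled, or $z$ lies on a controlled irreducible curve. In the last case repeat the argument on that curve, using Lemma \ref{curve}. Either one of the three conclusions holds, or $z$ lies in a controlled finite set, which gives (i).
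\end{proof}

\section{Final bound}

\begin{proof}[Proof of Theorem {\upshape 2}]
If a coordinate is constant on $C$, then (a) follows from (E1). Assume neither is constant. Lift $(j_1,j_2)$ to $P\in X^\circ(\Qb)$ with $j(E_{s_i(P)})=j_i$. A non-CM point of the plane model has a unique preimage in $Y_0(N)$, so $P$ has degree at most $6d$. From now on let $d$ denote this degree, let $P_1,\dots,P_d$ be the conjugates of $P$, and put $h=h(P)$. Take $K=c_1d\log M$, where $c_1$ is large and exceeds the degree and height of an equation of $C$.

It suffices to show that $h$ is controlled or that (b) holds with controlled $a,b$. If $M$ is controlled, then $(j_1,j_2)$ is an isolated point of the controlled set $C\cap\{\Phi_N=0\}$, and $h$ is controlled. So suppose that $h$, $M$, and $\max(a,b)$ in any relation as in (b) all exceed a sufficiently large fixed power of $K$. Proposition \ref{pairing}(c) gives
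$$\eta:=\langle P,P\rangle\geqslant h/2.$$
The divisor $D=\sum P_i$ defines a class in $J(\QQ)\otimes\RR$. Put $T=K^6$ and $T'=M/4\pi^2T$. By Proposition \ref{winding},
\begin{equation}\label{identity}
\sum_n\frac{e^{-n/T}}n\langle D,B_nD\rangle=\sum_n\frac{e^{-n/T'}}n\langle D,WB_nD\rangle.
\end{equation}
Expand both sides into terms $\langle P_i,Q\rangle$, with $Q$ occurring in $B_nP_j$ or $WB_nP_j$. Call a term \textit{proper} if $Q\neq P_i$.

We first bound the right side. By (E1), a point $Q$ of $WB_nP_j$ has $h(Q)\ll h\log2n$. By Proposition \ref{pairing}(a) and Lemma \ref{degrees}(a), the proper terms contribute at most
$$O\Big(\frac{d^2h}{M}\sum_n\frac{b_n\log2n}{n}e^{-n/T'}\Big)=O\Big(\frac{d^2h(\log M)^4}{T}\Big)\leqslant\frac{d\eta}{10}.$$
For the improper terms, choose lifts $\tau_i$ of the $P_i$ to the upper half plane. Since $\tau_j$ is not quadratic, the $\gamma\in R$ with $W\gamma\tau_j=\tau_i$, if there are any, are the nonzero integer multiples of one matrix. Let $n_{ij}$ be its determinant. As $W$ exchanges $s_1$ and $s_2$, we get a relation as in (b) with $a,b\leqslant n_{ij}$. So $n_{ij}\geqslant20d$, and the improper terms contribute at most $\eta\sum_{i,j}\zeta(2)/n_{ij}\leqslant d\eta/10$. Thus the right side of (\ref{identity}) is at most $2d\eta/10$.

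On the left side, the terms with $n>T^2$ contribute at most $d\eta/10$ in absolute value, by Lemma \ref{degrees} and $\langle D,D\rangle\leqslant d^2\eta$. Among the others, the improper terms are nonnegative, and those with $n=1$ contribute $e^{-1/T}d\eta\geqslant9d\eta/10$. There remains a controlled number $K_1$ of proper terms, each with coefficient at most $1$.

Consider one of them, $\langle P_i,Q\rangle$. Both points have controlled degree and height $O(h)$. Their images in $U^2$ lie on preimages of Hecke translates, of controlled degree, of conjugates of $C$. The components of these curves are admissible, by (C1), (C2), and the assumption that $C$ is not special. So Proposition \ref{separation} applies. Its alternative (i) would make $h$ controlled, by (E1), and (ii) would give (b) with controlled $a,b$. Hence (iii) holds, and Proposition \ref{pairing}(b) yields
$$-\langle P_i,Q\rangle\leqslant O(h/L+M^{-1/3}h)+K^{O(1)}.$$
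Take $L=KK_1$. Since $h$ and $M$ are large, the bound is at most $\eta/10K_1$. The left side of (\ref{identity}) is therefore at least $7d\eta/10$. This is a contradiction, so (a) or (b) holds.

Finally, suppose $C$ is not reversible. In case (b), the point $(\sigma j_1,\sigma j_2)$ lies in the finite controlled set $C^\sigma\cap C_{a,b}$. So (a) holds in every case, after increasing $A$. Then (E2) bounds $N$ by a power of $c\,d\log2N$, which gives the last assertion after increasing $A$ and $c$ once more.
\end{proof}

\appendix
\section{Point counting}

Here we deduce Theorem 3 from Theorem 2. The argument is the Pila-Zannier method as used by Habegger and Pila \cite[\S5]{HP1}. Implied constants may now depend on $C$.

After projecting, we may assume that every coordinate belongs to one of the two pairs. Consider points of $C$ at which the first pair satisfies $\Phi_N=0$ and the second satisfies $\Phi_{N'}=0$, and assume there is at least one. Regard the pairs as the two edges of a graph on the coordinates. No connected component of this graph contains two constant coordinates, since these would be isogenous and $C$ would lie in a proper special subvariety. By \cite[Theorem 2]{HP1} we may discard the points with a CM coordinate.

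Let $d$ be the degree of one of the remaining points. The projection to the pair $\{i,j\}$ is nonconstant, so Theorem 2 gives $N\ll d^A$ and bounds the height of every coordinate by $O(d^{O(1)})$. By (E2), also $N'\ll d^{O(1)}$.

Let $Z$ be the set of $(\gamma,\gamma',\tau)$ such that $\gamma,\gamma'\in\GL_2^+(\RR)$, the tuple $\tau$ lies in the standard fundamental domain and maps to $C$, and $\tau_j=\gamma\tau_i$, $\tau_l=\gamma'\tau_k$. This set is definable in $\RR_{\mathrm{an},\exp}$. The conjugates of our point give $\gg d$ elements of $Z$ with distinct $\tau$. By \cite[Lemma 5.2]{HP1}, their matrices can be chosen rational of multiplicative height $O(d^{O(1)})$. If $d$ is large, the counting theorem \cite[Corollary 7.2]{HP2} gives a real analytic path in $Z$ along which $(\gamma,\gamma')$ is semialgebraic and $\tau$ is nonconstant.

Let $r$ be the number of nonconstant coordinates. Along the path, the entries of $\gamma,\gamma'$ generate a field of transcendence degree at most $1$. The graph has $r-2$ components without a constant coordinate, so the coordinates of $\tau$ have transcendence degree at most $r-1$. On the other hand, the Ax-Schanuel theorem for $j$ \cite{PT} says that the $r$ nonconstant coordinates of $\tau$, together with their $j$-invariants, have transcendence degree at least $r+1$. The $j$-invariants contribute only $1$, which is a contradiction.

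Hence $d$ is bounded, and so are $N$ and $N'$. This proves the first statement of Theorem 3. The others follow from \cite[Theorem 2]{HP1} and, for two reversible pairs with a common coordinate, from \cite[Theorem 1.3]{Papas2}. \qed

\end{document}
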